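\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\PW}{\mathbb P^{\mathrm{WP}}_g}
\newcommand{\PS}{\mathbb P^{\mathrm S}_g}
\newcommand{\EW}{\mathbb E^{\mathrm{WP}}_g}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{The Siegel and Weil--Petersson measures in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random curve of genus $g$ can be sampled through its hyperbolic metric, with the Weil--Petersson volume, or through its Jacobian, with the Siegel volume. We prove that the two models are mutually contiguous as $g\to\infty$: they have the same typical properties. Their relative density converges to an explicit product over closed geodesics, governed by the Eisenstein series $E_2$.

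The reason is that the Torelli map is almost an isometry. At a typical curve the two K\"ahler forms differ by an operator of bounded Hilbert--Schmidt norm, whose limiting spectrum we compute. As applications, we obtain the spectral gap of a random curve in the Siegel model, and the limit laws of its length spectrum and of the successive minima of its period lattice.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A point $X$ of the moduli space $\M_g$ has two classical descriptions, each with its own K\"ahler form:
\begin{enumerate}
\item $X$ is a hyperbolic surface. This gives the Weil--Petersson form $\omega$, which we normalise to represent $\kappa_1$.
\item $X$ is determined by its period matrix $\tau$. This gives the Siegel form $\sigma=-\frac{6i}{\pi}\partial\bar\partial\log\det\operatorname{Im}\tau$, which represents $12\lambda_1$ and is positive off the hyperelliptic locus.
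\end{enumerate}
Put $N=3g-3$. We write $\PW$ and $\PS$ for the probability measures proportional to $\omega^N$ and $\sigma^N$, and
\[
\rho=\sigma^N/\omega^N .
\]

The two total volumes are intersection numbers on $\Mb_g$. Eynard and Lewa\'nski \cite{EL} looked for structure shared in all genera by $\psi$-integrals, Weil--Petersson volumes and Hodge integrals; their conjecture on $\psi$-integrals was proved in \cite{EM}. We ask the corresponding question for the measures behind the numbers.

For $\PW$, Mirzakhani's integration formula turns intersection numbers into geometry, and a typical surface is now well understood. Much less is known for other natural measures on $\M_g$ (see \cite{Pe}). In particular, $\sigma$ has no expression in Fenchel--Nielsen coordinates that would play the same role. What does a typical Jacobian look like? We answer this by comparing $\PS$ with $\PW$.

\subsection{Low genus cases}
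The mean of $\rho$ is $\int(12\lambda_1)^N/\int\kappa_1^N$. The known values of these integrals \cite{Fa,Gr} give
\[
\begin{array}{c|cccc}
g&2&3&4&5\\ \hline
\EW\rho&40.19&20.04&16.18&14.64
\end{array}
\]
Although $\rho$ is a determinant of size $3g-3$, its mean does not grow. We shall see that it tends to $e^{c_0}=11.446\ldots$, where
\[
c_0=\int_0^{2\pi}\frac{1-\cos\theta}{\theta}\,d\theta .
\]
A bounded mean still allows the two measures to live on different parts of $\M_g$. Our main result excludes this.

\subsection{Results of the paper}
Throughout, $\gamma$ runs over unoriented primitive closed geodesics, of length $\ell_\gamma$. Let
\[
\phi(x)=\frac{\sinh^2(\sqrt x/2)}{x},\qquad d\nu=\phi(\ell^2)\,d(\ell^2)=\frac{\cosh\ell-1}{\ell}\,d\ell .
\]
The function $\phi$ is entire. Under $\PW$ the lengths $\ell_\gamma$ converge to a Poisson process of intensity $\nu$ \cite{MP}. Define
\[
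E_2(\ell)=1-24\sum_{n\ge1}\frac{ne^{-n\ell}}{1-e^{-n\ell}},\qquad
\Lambda(\ell)=\ell^2E_2(\ell),\qquad
p(\ell)=\frac{\phi(\Lambda(\ell))\,\Lambda'(\ell)}{2\ell\,\phi(\ell^2)} .
\]
The map $\Lambda$ is an increasing bijection from $(0,\infty)$ to $(-4\pi^2,\infty)$.

\begin{theorem}[Main theorem]\label{main}
Let $g\to\infty$.
\begin{enumerate}
\item The measures $\PS$ and $\PW$ are mutually contiguous: for any Borel sets $A_g\subset\M_g$,
\[
\PS(A_g)\to0\iff\PW(A_g)\to0 .
\]
\item The densities $\rho$ are uniformly integrable under $\PW$, and for every $\eta>0$
\[
\lim_{L\to\infty}\limsup_{g\to\infty}\PW\Big(\Big|\rho-e^6\prod_{\ell_\gamma\le L}p(\ell_\gamma)\Big|>\eta\Big)=0 .
\]
\item Under $\PS$, the numbers $\Lambda(\ell_\gamma)$ converge in law to the Poisson process of intensity $\phi(x)\,dx$ on $(-4\pi^2,\infty)$.
\end{enumerate}
\end{theorem}

The two models therefore share one intensity $\phi$. To pass from the first to the second, one replaces $\ell^2$ by $\ell^2E_2(\ell)$, so that lengths may become imaginary, up to $2\pi i$.

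Behind this lies a comparison of the metrics. Let $1+H$ be the Hermitian endomorphism of $T_X\M_g$ that expresses $\sigma$ in terms of $\omega$. Let $H_\ell$ be the diagonal operator with eigenvalues $t_n(\ell)-1$, $n\in\mathbb Z$, where
\begin{equation}\label{tn}
t_0(\ell)=\frac{\Lambda'(\ell)}{2\ell},\qquad
t_n(\ell)=\frac{4\pi^2n^2+\Lambda(\ell)}{4\pi^2n^2+\ell^2}\quad(n\ne0).
\end{equation}
We compare self-adjoint Hilbert--Schmidt operators by the pseudo-distance
\[
\operatorname{dist}(H,H')=\inf_{U}\|H\oplus0-U(H'\oplus0)U^*\|_{HS},
\]
where $U$ is unitary and $0$ acts on a separable infinite-dimensional space.

\begin{theorem}\label{torelli}
Under either measure, $H$ converges in law to $\bigoplus_{\ell\in\Pi}H_\ell$, where $\Pi$ is the limiting length process for that measure. In particular $\|H\|_{HS}$ is tight, and so is the number of eigenvalues of $\sigma/\omega$ outside any fixed neighbourhood of $1$.
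\end{theorem}

\subsection{Applications}
By contiguity, every property that holds with $\PW$-probability tending to $1$ holds for random Jacobians. For example, \cite{AM,HMT} and \cite{Mi13} give the following.

\begin{corollary}
For every $\eta>0$, with $\PS$-probability tending to $1$, the first non-zero Laplace eigenvalue of $X$ exceeds $\frac14-\eta$ and its diameter is $O(\log g)$.
\end{corollary}

The period lattice is $H^1(X,\mathbb Z)$, with $\|\alpha\|^2=\int\alpha\wedge*\alpha$ on harmonic representatives. Let $m_1\le m_2\le\cdots$ be its squared successive minima. Buser and Sarnak \cite{BS} showed that $m_1=O(\log g)$ for all Jacobians, whereas $m_1$ can be of order $g$ for other principally polarised abelian varieties. We find the typical behaviour.

\begin{theorem}\label{lattice}
Let $\ell_1\le\ell_2\le\cdots$ be the lengths $\ell_\gamma$. For each fixed $k$, $m_k-\ell_k/\pi\to0$ in probability under either measure. In particular, for $t>0$,
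\[
\PS(m_1>t)\longrightarrow\exp\Big(-\int_{-4\pi^2}^{\Lambda(\pi t)}\phi(x)\,dx\Big).
\]
\end{theorem}

\subsection*{Structure of the paper}
Section \ref{known} collects earlier results. Section \ref{bergman} expresses $H$ through Bergman kernels and solves the case of a cylinder. Section \ref{estimates} contains the key estimate, which bounds the kernel of $H$ in terms of the Dirichlet domain. Section \ref{mass} computes the limit of $\EW\rho$. Theorems \ref{main} and \ref{torelli} are proved in Section \ref{proofs}, and Theorem \ref{lattice} in Section \ref{application}.

\section{Known results on the two volume forms}\label{known}

\subsection{Volumes as intersection numbers}
We have $\int_{\M_g}\omega^N=\int_{\Mb_g}\kappa_1^N$ by Wolpert \cite{Wo90}. We also have $\int_{\M_g}\sigma^N=\int_{\Mb_g}(12\lambda_1)^N$, because polynomials in the Chern forms of the Hodge metric represent the corresponding classes of the canonical extension \cite[\S5]{CKS}, \cite[\S5]{Ko}. Mumford's formula reads $12\lambda_1=\kappa_1+\delta$, where $\delta$ is the boundary class.

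\subsection{Mirzakhani--Zograf estimates}
Let
\[
V_{g,n}(\mathbf L)=\int_{\Mb_{g,n}}\exp\Big(2\pi^2\kappa_1+\tfrac12\sum L_i^2\psi_i\Big)
=\sum_{d}[\tau_d]_{g,n}\prod_i\frac{(L_i/2)^{2d_i}}{(2d_i+1)!},
\]
and write $V_{g,n}=V_{g,n}(0)$, $V_g=V_{g,0}$. We use the following facts from \cite{Mi13,MZ}.
\begin{itemize}
\item[(V1)] $0\le[\tau_d]_{g,n}\le V_{g,n}$, and $[\tau_d]_{g,n}/V_{g,n}\to1$ for fixed $n,d$. Hence $|V_{g,n}(\mathbf L)|\le V_{g,n}e^{\sum|L_i|/2}$.
\item[(V2)] $V_{g-1,n+4}\le V_{g,n+2}$ for $n\ge0$.
\item[(V3)] For fixed $n$, $V_{g,n}\sim C_{MZ}\,w(2g-2+n)$. Here $w(m)=(m-1)!\,(4\pi^2)^m/\sqrt m$, and $C_{MZ}>0$ does not depend on $n$.
\item[(V4)] $V_{g-1,2}+\sum_{0<i<g}V_{i,1}V_{g-i,1}\le CV_g$.
\end{itemize}
By (V2) and (V3), $V_{g,n}\le Cw(2g-2+n)$ for all $g,n$. By (V1), (V4) and Mirzakhani's integration formula \cite{Mi07}, for all $g$ and all $F\ge0$,
\begin{equation}\label{moment}
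\EW\sum_{\gamma\text{ simple}}F(\ell_\gamma)\le C\int_0^\infty F(\ell)\,\ell e^\ell\,d\ell .
\end{equation}

\subsection{Weil--Petersson random surfaces}
Under $\PW$ the following hold as $g\to\infty$.
\begin{itemize}
\item[(R1)] The lengths $\ell_\gamma$ converge in law, as a point process on $[0,\infty)$, to the Poisson process $\Pi$ of intensity $\nu$ \cite{MP}.
\item[(R2)] With probability tending to $1$, the first non-zero Laplace eigenvalue exceeds a positive universal constant \cite{Mi13}.
\item[(R3)] With probability tending to $1$, the geodesics with $\ell_\gamma<\frac18\log g$ are simple and have pairwise disjoint embedded collars of width $\frac18\log g$ \cite{MT}.
\end{itemize}

\subsection{Related work}
By the local index theorem of Zograf and Takhtajan \cite{ZT}, $\sigma-\omega$ is a multiple of $\partial\bar\partial\log Z'(1)$, where $Z$ is the Selberg zeta function. Second variations of $Z$ were studied in fixed genus in \cite{FRZ}, and $\log Z'(1)$ on random surfaces in \cite{Na}. We do not use $Z$, and work with the Bergman kernel instead. Grushevsky \cite{Gr} expressed the degree of the Jacobian locus through $\int\lambda_1^N$ and bounded it using Weil--Petersson volumes. Estimates of period matrices through collars go back to \cite{BS}; see also \cite{Mu,BMMS}.

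Two ideas below are borrowed. Comparing Bergman kernels by cutting off and solving $\bar\partial$ is the standard method of H\"ormander. Deducing contiguity from a limiting density that is a product over short cycles follows the pattern of random regular graphs \cite{Ja}.

\section{Structure imposed by the Bergman kernel}\label{bergman}

\subsection{The operator $H$}
On a hyperbolic surface let $\mu$ be the area measure divided by $4\pi$, so that $\mu(X)=g-1$. Sections of the powers $K^m$ of the canonical bundle carry the hyperbolic pointwise norm and the $L^2(\mu)$ product.

For $m=1,2$, let $P_m$ be the orthogonal projection onto holomorphic sections of $K^m$. Choose a unit vector in $K_x$, and let $B_m^x$ be the holomorphic section with $\langle f,B_m^x\rangle=f(x)$ for all holomorphic $f$. Put
\[
H^x=3(B_1^x)^2-B_2^x,\qquad \eps(x)=B_1^x(x)-1=\|B_1^x\|^2-1 .
\]

\begin{proposition}\label{operator}
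Identify $T_X\M_g$ antilinearly with $H^0(X,K^2)$. Then $H$ is the integral operator with kernel $H^x(y)$, and
\begin{equation}\label{det}
\rho=\det(1+H)=e^{6+3\|\eps\|^2}\det\nolimits_2(1+H),
\end{equation}
where $\det_2(1+H)=\det\big((1+H)e^{-H}\big)$.
\end{proposition}

\begin{proof}
Let $q\in H^0(K^2)$ correspond to the harmonic Beltrami differential of pointwise norm $|q|$. In this direction, the Hermitian form of $\omega$ is $\frac{i}{2\pi}\cdot\frac1\pi\int|q|^2\,d\mathrm{Area}=\frac{i}{2\pi}\cdot4\|q\|^2$ \cite{Wo86}.

The curvature of the determinant of the Hodge bundle is the squared Hilbert--Schmidt norm of the Kodaira--Spencer map $H^{1,0}\to H^{0,1}$. For an orthonormal basis $(\alpha_j)$ of $H^0(K)$, the form of $\sigma$ is therefore $\frac{i}{2\pi}\cdot12\sum_{j,k}|\langle q,\alpha_j\alpha_k\rangle|^2$. So $1+H$ has kernel $3(B_1^x)^2$, while the identity has kernel $B_2^x$.

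Finally $\int\eps\,d\mu=g-(g-1)=1$, whence
\[
\tr H=3\int(1+\eps)^2d\mu-3(g-1)=6+3\|\eps\|^2 .\qedhere
\]
\end{proof}

We extend $H$ by zero to all of $L^2(X,K^2)$. Then $\|H\|_{HS}^2=\int\|H^x\|^2d\mu(x)$.

\subsection{The case of a cylinder}
Let $\C_\ell$ be the strip $\{z=s+i\theta:|\theta|<\pi/2\}$ modulo $s\mapsto s+\ell$, with the metric $|dz|/\cos\theta$. Let $\C_\ell(R)$ be the $R$-neighbourhood of its closed geodesic. The same formulas define on $\C_\ell$ an operator $H_\ell$ and a function $\eps_\ell$. The next result shows that this notation agrees with the introduction.

\begin{proposition}\label{cylinder}
\begin{enumerate}
\item On holomorphic sections, $1+H_\ell$ has the eigenvalues \eqref{tn}, all positive. The map $\Lambda$ increases from $-4\pi^2$ to $\infty$.
\item $p(\ell)=\det(1+H_\ell)=e^{3\|\eps_\ell\|^2}\det_2(1+H_\ell)$.
\item For $\ell\ge1$, $\|H_\ell\|_{HS}^2+\|\eps_\ell\|^2+|p(\ell)-1|\le C\ell^2e^{-2\ell}$.
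\item $p-1$ is $\nu$-integrable, and $\int(p-1)\,d\nu=c_0-6$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The sections $e^{i\xi z}dz^m$, with $\xi\in\frac{2\pi}\ell\mathbb Z$, form an orthogonal basis. Their squared norms are $\frac{\ell}{4\pi}\frac{\sinh\pi\xi}{\xi}$ for $m=1$, and $\frac{\ell}{8\pi}\frac{\sinh\pi\xi}{\xi(1+\xi^2)}$ for $m=2$. Put $\zeta=z-\bar z'$ and $b_n=n\ell/2$. By Poisson summation the two Bergman kernels are
\[
S(\zeta)=\frac{4\pi}{\ell}\sum_\xi\frac{\xi\,e^{i\xi\zeta}}{\sinh\pi\xi}=\sum_{n\in\mathbb Z}\frac1{\cosh^2(\zeta/2+b_n)},\qquad
2(S-S'')=\sum_{n\in\mathbb Z}\frac3{\cosh^4(\zeta/2+b_n)} .
\]
So $1+H_\ell$ is diagonal, and its eigenvalues are the ratios of the Fourier coefficients of $3S^2$ and $2(S-S'')$. They are positive, since the coefficients of $S$ are.

The function $S$ is elliptic, with periods $\ell$ and $2\pi i$ and a single pole at $i\pi$. As $E_2=1-6\sum_{n\ge1}\sinh^{-2}b_n$, we have
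\[
S(i\pi+u)=-4u^{-2}+\tfrac13E_2+O(u^2).
\]
Hence $3S^2+2S''-2E_2S$ has no pole and is constant. For $\xi\ne0$ the eigenvalue is thus $(\xi^2+E_2)/(\xi^2+1)$, as claimed.

For $\xi=0$, use
\[
\int_{\mathbb R}\frac{d\zeta}{\cosh^2(\zeta/2)\cosh^2(\zeta/2+b)}=\frac{8(b\coth b-1)}{\sinh^2b},
\]
which equals $8/3$ at $b=0$. The mean of $S$ is $4/\ell$, so the eigenvalue is
\begin{equation}\label{t0}
1+6\sum_{n\ge1}\frac{b_n\coth b_n-1}{\sinh^2b_n}=\frac{\Lambda'(\ell)}{2\ell}.
\end{equation}
Thus $\Lambda'>0$. Also $\Lambda(0^+)=-24\sum n^{-2}=-4\pi^2$.

(2) The product formula for $\sinh$ gives $\prod_{n\neq0}t_n=\phi(\Lambda)/\phi(\ell^2)$, so $\det(1+H_\ell)=p(\ell)$. It remains to show that $\tr H_\ell=3\|\eps_\ell\|^2$. With $y=\tan\theta$ we have $d\mu=ds\,dy/4\pi$ and
\begin{equation}\label{diag}
B_m^x(x)=(2m-1)\sum_{n\in\mathbb Z}(\cosh b_n+iy\sinh b_n)^{-2m}.
\end{equation}
The terms with $n\ne0$ are summable in $L^1(\mu)$, and each has integral zero over $y\in\mathbb R$. Integrating $H^x(x)=3\eps_\ell^2+6\eps_\ell-(B_2^x(x)-3)$ gives the claim.

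(3) For $\ell\ge1$, \eqref{diag} gives $\sup|\eps_\ell|\le Ce^{-\ell}$ and $\int|\eps_\ell|\,d\mu\le C\ell e^{-\ell}$. By \eqref{t0}, $|t_0-1|\le C\ell e^{-\ell}$, and for $n\neq0$ we have $|t_n-1|\le Ce^{-\ell}/(1+\xi^2)$. These bound the first two terms. The bound on $p-1$ then follows from (2).

(4) We have $p\,d\nu=\phi(\Lambda)\,d\Lambda$, which has finite mass near $\ell=0$. With (3), this gives integrability. Since $\int_{-4\pi^2}^0\phi=c_0$,
\[
\int_0^L(p-1)\,d\nu=c_0-\int_{\Lambda(L)}^{L^2}\phi(x)\,dx .
\]
The last interval has length $\sim24L^2e^{-L}$, and $\phi\sim e^L/4L^2$ on it. So the last integral tends to $6$.
\end{proof}

\section{Estimates on surfaces with a spectral gap}\label{estimates}

Fix $a\in(0,1)$. Call a closed surface $X$ \emph{$a$-good} if its systole and its first non-zero Laplace eigenvalue are at least $a$. In this section $X$ is $a$-good, and constants $C$ depend only on $a$.

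We use two standard inequalities, for $m=1,2$:
\begin{align}
\sup|f|&\le C\|f\| &&\text{for $f$ a holomorphic section of $K^m$},\label{sup}\\
\|s-P_ms\|&\le C\|\bar\partial s\| &&\text{for $s$ a Lipschitz section of $K^m$}.\label{dbar}
\end{align}
The first is the mean value inequality. It shows that $\|B^x_m\|$, $\sup|B_m^x|$, $\|H^x\|$ and $|\eps|$ are at most $C$. For $m=2$, the second is the Bochner--Kodaira inequality. For $m=1$ it follows from the spectral gap, because $s-P_1s=\partial f$ for a function $f$ with $\bar\partial\partial f=\bar\partial s$.

\subsection{A bound by the Dirichlet domain}
On the unit disc $\D$, the Bergman section of $K$ at $y$ is denoted $k^y$. It satisfies $|k^y|=\cosh^{-2}(d(y,\cdot)/2)$, and $k^0=2\,dz$. The measure $|k^0|^2d\mu$ is Euclidean area divided by $\pi$.

\begin{lemma}\label{repro}
Let $\chi$ be a real, compactly supported Lipschitz function on $\D$, equal to $1$ on the unit ball about $y$. There is a section $e$ of $K^m$ with $|e|\le C|d\chi|\,|k^y|^m$ such that, for every holomorphic section $f$ on $\D$,
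\[
f(y)=\big\langle f,\,(2m-1)\chi\,(k^y)^m+e\big\rangle .
\]
\end{lemma}

\begin{proof}
Take $y=0$ and write $f=F\cdot(k^0)^m$. Pair $\chi F$ with the identity of distributions
\[
\partial_{\bar z}\frac{(1-|z|^2)^{2m-1}}{z}=\pi\,\mathrm{Dirac}_0-(2m-1)(1-|z|^2)^{2m-2}.
\]
This gives the formula with $e=-\partial_z\chi\cdot\frac{1-|z|^2}{\bar z}\,(k^0)^m$.
\end{proof}

For $x\in X$, write $X=\Gamma\backslash\D$ with $0$ above $x$. Let $D$ be the open Dirichlet polygon centred at $0$. Let $\mathcal N\subset\D$ be the set of points at distance at most $1$ from $\D\setminus D$, and put
\[
\beta(x)=\int_{\mathcal N}|k^0|^2\,d\mu\le1 .
\]

\begin{proposition}\label{key}
For all $x\in X$, $\ \|H^x\|^2+\eps(x)^2\le C\beta(x)^{5/3}$.
\end{proposition}

The exponent exceeds $1$, and this will make the contribution of long loops summable.

\begin{proof}
Write $\beta=\beta(x)$. As the left-hand side is bounded, we may assume that $\beta$ is small. Let $r=d(0,\D\setminus D)$ be the injectivity radius at $x$. The set $\mathcal N$ contains a unit ball centred at distance $r$ from $0$, so $\beta\ge e^{-2r}/C$. Consequently
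\begin{equation}\label{onN}
|k^0|^2\le C\beta\ \text{ on }\mathcal N,\qquad\text{and}\qquad T:=\tfrac13\log(1/\beta)\le r-2 .
\end{equation}
Let $\chi=\min(1,d(\cdot,\D\setminus D))$. We regard sections on $D$ as sections on $X$, defined almost everywhere. After multiplication by $\chi$, holomorphic sections on $\D$ become Lipschitz on $X$.

\emph{Step 1: one-forms.} Let $d(0,y)\le T$. Lemma \ref{repro} gives a section $s^y=\chi k^y+e^y$ on $X$ with $P_1s^y=B_1^y$. It equals $k^y$ off $\mathcal N$, and $|s^y|\le C|k^y|$ everywhere. Since $|k^y|\le e^{d(0,y)}|k^0|$, inequality \eqref{dbar} gives
\begin{equation}\label{defect}
\|(1-P_1)s^y\|\le\|e^y\|+C\|\bar\partial(\chi k^y)\|\le Ce^{d(0,y)}\beta^{1/2}.
\end{equation}
Put $u=B_1^x-k^0$ on $D$. Taking $y=0$ shows that $\|u\|\le C\beta^{1/2}$.

Near $0$ there is a better bound. We have
\[
B_1^x(y)=\langle s^0,s^y\rangle-\langle(1-P_1)s^0,(1-P_1)s^y\rangle .
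\]
The first term differs from $\int_\D k^0\,\overline{k^y}\,d\mu=k^0(y)$ by at most $C\int_{\mathcal N}|k^0||k^y|\,d\mu$. The second is controlled by \eqref{defect}. Therefore
\[
|u(y)|\le Ce^{d(0,y)}\beta\qquad\text{for }d(0,y)\le T .
\]
In particular $|\eps(x)|\le C\beta$. Splitting $D$ at distance $T$ from $0$, we also get
\[
\|k^0u\|^2\le C\beta^2e^{T}+Ce^{-2T}\beta\le C\beta^{5/3}.
\]

\emph{Step 2: quadratic differentials.} Let $q\in H^0(X,K^2)$ have norm $1$. Then
\[
\langle q,H^x\rangle=\big(3\langle q,(k^0)^2\rangle-q(x)\big)+6\langle q,k^0u\rangle+3\langle q,u^2\rangle ,
\]
with all products taken over $D$. By Lemma \ref{repro} for $m=2$ and \eqref{onN}, the first term is at most $C(\int_{\mathcal N}|k^0|^4d\mu)^{1/2}\le C\beta$ in modulus. The second is at most $C\beta^{5/6}$. By \eqref{sup}, the third is at most $C\|u\|^2\le C\beta$. As $H^x$ is holomorphic, $\|H^x\|\le C\beta^{5/6}$.
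\end{proof}

\subsection{Comparison with a cylinder}

\begin{lemma}\label{collar}
Given $a,L,R,\eta$, there is $W_0>R$ with the following property. Suppose that $X$ is $a$-good and contains an embedded collar $\C_\ell(W)$, with $\ell\le L$ and $W\ge W_0$. Then for all $x\in\C_\ell(R)$,
\[
\|H^x-\mathbf 1_{\C_\ell(W)}H_\ell^x\|+|\eps(x)-\eps_\ell(x)|\le\eta .
\]
\end{lemma}

\begin{proof}
Fix $m\in\{1,2\}$. Let $b$ be the Bergman section of $K^m$ at $x$ for $\C_\ell$. Let $b_W$ be the one for $\C_\ell(W)$, extended by zero. The reproducing property gives $\|b_W-b\|^2=b_W(x)-b(x)$.

By the Fourier expansion, this quantity is continuous in $(\ell,x)$ and decreases to $0$ as $W\to\infty$. By Dini's theorem, the convergence is uniform for $\ell\in[a,L]$ and $x\in\C_\ell(R)$. In particular, the norm of $b$ outside $\C_\ell(W-1)$ tends to $0$ uniformly.

Let $\chi$ be a $1$-Lipschitz cutoff, equal to $1$ on $\C_\ell(W-1)$ and to $0$ outside $\C_\ell(W)$. On $X$ we have $B_m^x=P_mb_W$, so \eqref{dbar} gives
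\[
\|B_m^x-\chi b\|\le\|b_W-\chi b\|+C\|\bar\partial(\chi b)\|\longrightarrow0 .
\]
Both $B_1^x$ and $b$ are bounded pointwise by $C$, so for $m=1$ the squares also converge in $L^2$. Since $\eps(x)=\|B_1^x\|^2-1$, the lemma follows.
\end{proof}

\section{The total mass}\label{mass}

Intersection theory enters through the following normalisation. It will show that no Siegel mass escapes to atypical surfaces.

\begin{proposition}\label{total}
$\EW\rho\to e^{c_0}$ as $g\to\infty$.
\end{proposition}

\begin{proof}
By Section \ref{known}, $V_g\,\EW\rho=\int_{\Mb_g}e^{2\pi^2(\kappa_1+\delta)}$. The standard expansion of $e^{2\pi^2\delta}$ over stable graphs $G$ attaches to each edge the class
\[
\frac{1-e^{-2\pi^2(\psi+\psi')}}{\psi+\psi'}=\int_0^{2\pi}e^{-\theta^2(\psi+\psi')/2}\,\theta\,d\theta .
\]
The class $\kappa_1$ restricts to the sum of the classes $\kappa_1$ at the vertices. Hence
\begin{equation}\label{graphs}
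V_g\,\EW\rho=\sum_G\frac1{|\Aut G|}\int_{[0,2\pi]^{E(G)}}\prod_vV_{g_v,n_v}(i\boldsymbol\theta_v)\prod_e\theta_e\,d\theta_e ,
\end{equation}
where $\boldsymbol\theta_v$ lists the values $\theta_e$ at the half-edges of $v$. By (V1), a graph with $n$ half-edges contributes at most $b^n\prod_vV_{g_v,n_v}/|\Aut G|$ in modulus, for an absolute constant $b$.

\emph{Graphs with one vertex.} With $k$ loops, $|\Aut G|=2^kk!$. By (V1) and (V3), the contribution divided by $V_g$ tends to
\[
\frac1{k!}\Big(\frac12\int_0^{2\pi}\frac{\sin^2(\theta/2)}{(\theta/2)^2}\,\theta\,d\theta\Big)^k=\frac{c_0^k}{k!}.
\]
As $V_{g-k,2k}\le CV_g$, dominated convergence gives the total $e^{c_0}$.

\emph{Graphs with several vertices.} Put $\chi=2g-2$ and $\chi_v=2g_v-2+n_v\ge1$. Label the vertices $0,\dots,j$ so that $\chi_0$ is maximal, and set
\[
m=\chi-\chi_0\ge j,\qquad M=\binom{m}{\chi_1,\dots,\chi_j}.
\]
Counting matchings of half-edges, these graphs contribute at most
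\[
\sum_{j\ge1}\frac{C^j}{j!}\sum_{(\chi_v)}\ \prod_{v=0}^jw(\chi_v)\sum_{n_v\le\chi_v+2}\frac{b^n(n-1)!!}{\prod_vn_v!},\qquad n=\sum_v n_v\text{ even}.
\]
We have $(n-1)!!\le\sqrt{n!}\le2^{n/2}\sqrt{n_0!\,(n-n_0)!}$. Each term of the inner sum is therefore at most
\[
\binom{n-n_0}{n_1,\dots,n_j}^{1/2}\prod_{v=0}^j\frac{(\sqrt2\,b)^{n_v}}{\sqrt{n_v!}} .
\]
Multinomial coefficients increase with their entries, so this one is at most $M(3m)^{2j}\prod_{v\ge1}\chi_v^{-2}$. Thus the inner sum is at most $C^jM^{1/2}m^j\prod_{v\ge1}\chi_v^{-1}$. Moreover
\[
\frac{\prod_vw(\chi_v)}{w(\chi)}=\frac{(\chi/\chi_0)^{3/2}}{\binom\chi mM\prod_{v\ge1}\chi_v^{3/2}},\qquad \frac{\chi}{\chi_0}\le j+1 .
\]
The contribution divided by $V_g$ is then at most
\begin{equation}\label{rest}
\sum_{m,j\ge1}\frac{(Cm)^j}{j!}\sum_{\chi_1,\dots,\chi_j}\frac{1}{\binom\chi mM^{1/2}\prod_{v\ge1}\chi_v^{5/2}} ,
\end{equation}
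where the inner sum keeps the constraints above.

We need two lower bounds. First, $M\ge m!/(m-j+1)!\ge(m/e)^{j-1}$. Second, $\binom\chi mM\ge\max(\chi,2^{m/4})$. The latter is clear if $m\le\chi/2$. Otherwise all $\chi_v<\chi/2$, so some partial sum $k$ of the $\chi_v$ lies in $[\chi/4,3\chi/4]$, and $\binom\chi mM\ge\binom\chi k\ge\max(\chi,2^{\chi/4})$. Together these give
\[
\tbinom\chi mM^{1/2}\ge\big(\tbinom\chi mM\big)^{1/4}M^{1/4}\ge\chi^{1/8}\,2^{m/32}(m/e)^{(j-1)/4}.
\]
So \eqref{rest} is at most $\chi^{-1/8}\sum_m2^{-m/32}m^{1/4}\exp(Cm^{3/4})$, which tends to $0$.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\subsection{Long loops}
Let $r(x)$ be the injectivity radius, and put $T_L(X)=\int_{\{2r>L\}}\beta^{5/3}\,d\mu$.

\begin{lemma}\label{tail}
$\sup_g\EW T_L\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
The complement of the Dirichlet polygon is a union of half-planes, one for each side. The side attached to $h\in\Gamma$ bounds a half-plane at distance $d(0,h0)/2$ from $0$.

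Such an $h$ represents a simple closed curve. Indeed, if $y$ is an interior point of that side, the segments from $0$ to $y$ and from $h^{-1}y$ to $0$ project to a simple loop. This is why the first moment bound \eqref{moment} will suffice.

Let $\beta_j(x)$ be the $|k^0|^2\mu$-mass of the $1$-neighbourhood of the half-planes with $d(0,h0)\in[j,j+1)$. Let $n_j(x)$ count the $h\in\Gamma$ that represent simple closed geodesics and satisfy $d(0,h0)<j+1$. Each of these neighbourhoods has Euclidean diameter $O(e^{-j/2})$ and lies within $O(e^{-j/2})$ of the unit circle. Hence
\[
\beta_j\le Ce^{-j}n_j,\qquad\beta_j\le Ce^{-j/2}.
\]

At distance $s$ from the axis, a translation of length $\ell$ displaces points by a distance $d$ given by
\begin{equation}\label{disp}
\sinh(d/2)=\sinh(\ell/2)\cosh s .
\end{equation}
The part of $\C_\ell$ where $d<j+1$ therefore has measure at most $Ce^{j/2}\ell/\sinh(\ell/2)$. Unfolding and applying \eqref{moment},
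\[
\EW\int n_j\,d\mu\le Ce^{j/2}\int_0^{j+1}\frac{\ell^2e^\ell}{\sinh(\ell/2)}\,d\ell\le C(1+j)^2e^j .
\]
It follows that $\EW\int\beta_j^{5/3}d\mu\le C(1+j)^2e^{-j/3}$. Where $2r>L$ we have $\beta\le\sum_{j\ge\lfloor L\rfloor}\beta_j$. Minkowski's inequality in $L^{5/3}$ concludes the proof.
\end{proof}

\subsection{Localisation at short geodesics}
Put
\[
H^{L}=\bigoplus_{\ell_\gamma\le L}H_{\ell_\gamma},\qquad s_L=\sum_{\ell_\gamma\le L}\|\eps_{\ell_\gamma}\|^2 .
\]

\begin{proposition}\label{local}
For every $\eta>0$,
\[
\lim_{L\to\infty}\limsup_{g\to\infty}\PW\Big(\operatorname{dist}(H,H^L)+\big|\|\eps\|^2-s_L\big|>\eta\Big)=0 .
\]
\end{proposition}

\begin{proof}
Fix $\eta'>0$. We choose the parameters in order. Each of the first three choices discards an event of probability at most $\eta'$ for large $g$.
\begin{itemize}
\item By (R1) and (R2), choose $a$ so that $X$ is $a$-good.
\item By Lemma \ref{tail}, for any large enough $L$ we may assume that $T_L$ is as small as we wish in terms of $a$ and $\eta$.
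\item By (R1), choose $n_0$ so that at most $n_0$ geodesics have $\ell_\gamma\le L$.
\item Choose $R$ large in terms of $a,L,n_0,\eta$.
\end{itemize}
By (R3), we may also assume that these geodesics have disjoint embedded collars of width $\frac18\log g$. Let $U$ be the union of their collars of width $R$.

By \eqref{disp}, $U$ contains every point with $2r\le L$ once $R$ is large. The kernel of $H$ is Hermitian, so Proposition \ref{key} gives
\[
\|H-\mathbf 1_UH\mathbf 1_U\|_{HS}^2+\int_{X\setminus U}\eps^2\,d\mu\le2\int_{X\setminus U}\big(\|H^x\|^2+\eps^2\big)\,d\mu\le C(a)\,T_L .
\]

The measure of $U$ is bounded independently of $g$. Write $\mathbf 1_R$ for the indicator function of $\C_{\ell_\gamma}(R)$. By Lemma \ref{collar}, as $g\to\infty$,
\[
\Big\|\mathbf 1_UH\mathbf 1_U-\bigoplus_\gamma\mathbf 1_RH_{\ell_\gamma}\mathbf 1_R\Big\|_{HS}\to0,\qquad
\int_U\eps^2\,d\mu-\sum_\gamma\|\mathbf 1_R\,\eps_{\ell_\gamma}\|^2\to0 .
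\]

Finally, $\|H_\ell-\mathbf 1_RH_\ell\mathbf 1_R\|_{HS}$ and $\|(1-\mathbf 1_R)\eps_\ell\|$ decrease to $0$ as $R\to\infty$. They are continuous in $\ell$, so the convergence is uniform on $[a,L]$. Removing the cutoffs $\mathbf 1_R$ therefore costs as little as we wish, by the choice of $R$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{torelli}}
Let $\Pi$ be the Poisson process of intensity $\nu$. By Proposition \ref{cylinder}(3), almost surely the sum $\sum_{\ell\in\Pi}(\|H_\ell\|_{HS}^2+\|\eps_\ell\|^2)$ is finite, and
\[
\rho_\infty=e^6\prod_{\ell\in\Pi}p(\ell)
\]
converges to a positive number. Together with (R1), the first fact shows that $\|H^L\|_{HS}$ and $s_L$ are tight as $g\to\infty$, with bounds independent of $L$.

By Proposition \ref{cylinder}(2),
\[
e^6\prod_{\ell_\gamma\le L}p(\ell_\gamma)=e^{6+3s_L}\det\nolimits_2(1+H^L).
\]
The function $\det_2(1+\cdot)$ is invariant under unitary conjugation, and Lipschitz on bounded sets of Hilbert--Schmidt operators \cite[Chapter 9]{Si}. Comparing with \eqref{det} and using Proposition \ref{local}, we obtain the limit in Theorem \ref{main}(2).

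Now let $g\to\infty$ using (R1), and then $L\to\infty$. This gives the joint convergence in law under $\PW$
\begin{equation}\label{joint}
\big(\{\ell_\gamma\},\,H,\,\rho\big)\Longrightarrow\Big(\Pi,\ \bigoplus_{\ell\in\Pi}H_\ell,\ \rho_\infty\Big).
\end{equation}
By Campbell's formula and Propositions \ref{cylinder}(4) and \ref{total},
\[
\mathbb E\rho_\infty=\exp\Big(6+\int(p-1)\,d\nu\Big)=e^{c_0}=\lim_{g\to\infty}\EW\rho .
\]
Non-negative random variables that converge in law, and whose means converge to the mean of the limit, are uniformly integrable. This completes the proof of (2).

We have $\PS(A)=\EW(\rho\mathbf 1_A)/\EW\rho$. If $\PW(A_g)\to0$, uniform integrability gives $\PS(A_g)\to0$. Conversely, for every $\eta>0$,
\[
\PW(A_g)\le\PW(\rho\le\eta)+\eta^{-1}\,\PS(A_g)\,\EW\rho .
\]
Since $\rho_\infty>0$ almost surely, $\PS(A_g)\to0$ implies $\PW(A_g)\to0$. This proves (1).

By \eqref{joint} and uniform integrability, the limit under $\PS$ of $(\{\ell_\gamma\},H)$ is the limit under $\PW$ reweighted by $e^{-c_0}\rho_\infty$. For $f\ge0$, Campbell's formula gives
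\[
e^{-c_0}\,\mathbb E\Big(\rho_\infty\,e^{-\sum_{\ell\in\Pi}f(\ell)}\Big)=\exp\int(e^{-f}-1)\,p\,d\nu .
\]
So the reweighted process is Poisson, with intensity $p\,d\nu=\phi(\Lambda)\,d\Lambda$. This proves (3) and Theorem \ref{torelli}.\qed

\section{Application: short vectors of the period lattice}\label{application}

\begin{proof}[Proof of Theorem \ref{lattice}]
By Theorem \ref{main}, it suffices to prove the first statement under $\PW$. By (R1)--(R3), we may assume that $X$ is $a$-good, has the collars of (R3), and satisfies $\ell_k/\pi+1\le B$ for a fixed $B$. Constants now depend on $a$ and $B$, and norms are taken with respect to hyperbolic area. Let $[\gamma]\in H^1(X,\mathbb Z)$ be the Poincar\'e dual of $\gamma$, for some orientation.

\emph{Step 1: short geodesics give orthogonal vectors.} Fix $L$. On the collar of width $W=\frac18\log g$ around a geodesic with $\ell_\gamma\le L$, take a $1$-Lipschitz cutoff $\chi(\theta)$ equal to $1$ on the collar of width $W-1$. Put
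\[
\alpha_\gamma=\frac{\chi\,d\theta}{\int\chi\,d\theta}.
\]
This closed form represents $\pm[\gamma]$. The form $d\theta$ is harmonic, with squared norm $\pi\ell_\gamma$ on the full cylinder. Hence $\|\alpha_\gamma\|^2=\ell_\gamma/\pi+o(1)$ and $\|d^*\alpha_\gamma\|=o(1)$, uniformly for $\ell_\gamma\in[a,L]$.

By the spectral gap, the exact part of a closed form $\alpha$ has squared norm at most $\|d^*\alpha\|^2/a$. The $\alpha_\gamma$ have disjoint supports. Therefore, uniformly in the integers $n_\gamma$,
\begin{equation}\label{gram}
\Big\|\sum_{\ell_\gamma\le L}n_\gamma[\gamma]\Big\|^2=(1+o(1))\sum_{\ell_\gamma\le L}n_\gamma^2\,\frac{\ell_\gamma}\pi .
\end{equation}

\emph{Step 2: there are no other short vectors.} Let $\alpha$ be a harmonic form with integer periods and $\|\alpha\|^2\le B$. Define $f=\exp(2\pi i\int\alpha):X\to S^1$. By \eqref{sup}, $f$ is $C$-Lipschitz. By the spectral gap, $\|f-f_0\|^2\le C$, where $f_0$ is the mean of $f$. As the area of $X$ tends to infinity, $|f_0|\to1$.

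Each point of $Z=\{|f-f_0|\ge\frac12\}$ is the centre of a ball of fixed small radius that contributes at least $1/C$ to $\|f-f_0\|^2$. So $Z$ is covered by at most $C$ unit balls. Compose $f$ with a degree one self-map of $S^1$ that collapses the arc $\{|z-f_0|<\frac12\}$ to a point. The result is homotopic to $f$ and constant outside these balls.

Each connected component of the union of the balls lies in a ball of bounded radius. By \eqref{disp} and (R3), such a ball is either an embedded disc, or lies in the embedded collar of a geodesic with $\ell_\gamma\le L$, for some $L=L(a,B)\ge\pi B$. A circle-valued map that is constant outside a disc has class zero. One that is constant outside the collar of $\gamma$ has class in $\mathbb Z[\gamma]$. Summing over the components, the class of $\alpha$ lies in $\sum_{\ell_\gamma\le L}\mathbb Z[\gamma]$.

Thus every lattice vector of squared norm at most $B$ lies in the sublattice described by \eqref{gram}. Its $k$-th squared successive minimum is $\ell_k/\pi+o(1)$, which is less than $B$. Hence $m_k=\ell_k/\pi+o(1)$. The formula for the law of $m_1$ follows from Theorem \ref{main}(3).
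\end{proof}

\end{document}
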